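\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{problem}{Problem}
\newcommand{\RR}{\mathrm R}
\newcommand{\HH}{\mathrm H}
\newcommand{\hh}{\mathrm h}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\hv}{h_{\mathrm{vol}}}
\newcommand{\Mt}{\widetilde M}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Heat kernel entropy and scalar curvature]{Entropy of the heat kernel\\ under a lower bound on the scalar curvature}
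\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Agol, Storm and Thurston conjectured that a closed three-manifold with scalar curvature at least $-6$ has volume entropy at most $2$. Kazaras, Song and Xu found counterexamples on every closed hyperbolic three-manifold. We prove that on aspherical manifolds the conjecture becomes true when entropy is measured by the heat kernel. The Kaimanovich entropy is at most $4$, the speed of Brownian motion is at most $2$, and the R\'enyi entropy of order $q\in[1/4,2]$ is at most $4/q$. Each equality characterizes hyperbolic metrics, and the last bound fails for small $q$. So far, only the case $q=2$ was known. We also bound the entropy from below in terms of the volume. The two bounds together imply Perelman's volume theorem, as the conjecture would have done.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

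\subsection{The state of the art.}

Let $(M,g)$ be a closed connected Riemannian three-manifold with scalar curvature $\RRR$ and universal cover $\Mt$. Fix $o\in\Mt$, write $d=\mathrm{dist}(o,\cdot)$, and let $p_t=p_t(o,\cdot)$ be the heat kernel of $\pa_t-\Delta$ on $\Mt$. Four classical invariants measure the size of $\Mt$ at infinity. One is the bottom $\lambda_0$ of the spectrum of $-\Delta$. The others are the \emph{Kaimanovich entropy}, the \emph{linear drift} and the \emph{volume entropy},
\[
\beta=-\lim_{t\to\infty}\frac1t\int p_t\log p_t\,d\mu,\qquad
\ell=\lim_{t\to\infty}\frac1t\int d\;p_t\,d\mu,\qquad
\hv=\lim_{r\to\infty}\frac{\log|B_r(o)|}{r}.
\]
By the work of Kaimanovich and Ledrappier (see \cite{Kai,Led}),
\begin{equation}\label{eq:chain}
4\lambda_0\le\beta,\qquad \ell^2\le\beta\le\hv^2 .
\end{equation}
For a hyperbolic metric, by which we mean one of sectional curvature $-1$, all the terms in \eqref{eq:chain} equal $4$.

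If $\Ric\ge-2g$, Bishop's theorem gives $\hv\le2$, so all four invariants are bounded by their hyperbolic values. Under this hypothesis, rigidity was proved by X.~Wang \cite{Wang} for $\lambda_0$ and $\beta$, and by Ledrappier and Wang \cite{LW} for $\hv$.

The question of replacing Ricci curvature by scalar curvature comes from volume comparison. Suppose that $M$ carries a hyperbolic metric $g_0$. Besson, Courtois and Gallot \cite{BCG} proved that $\hv^3\,\Vol(M,g)\ge8\,\Vol(M,g_0)$. Perelman's Ricci flow with surgery (see \cite{Per,AST}) shows that
\begin{equation}\label{eq:perelman}
\RRR\ge-6\quad\Longrightarrow\quad\Vol(M,g)\ge\Vol(M,g_0).
\end{equation}
The second theorem would follow from the first if the following statement from \cite{AST} were true.

\begin{conjecture}[Agol--Storm--Thurston]
A closed Riemannian three-manifold with $\RRR\ge-6$ satisfies $\hv\le2$.
\end{conjecture}

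The sharp result known in this direction is the bound $\lambda_0\le1$ of Munteanu and Wang \cite{MW1,MW2,MW3}. It holds under topological assumptions that include closed aspherical three-manifolds, and there equality forces $g$ to be hyperbolic. Versions in higher dimensions, based on the Dirac operator, are due to Davaux \cite{Dav} and to J.~Wang and Zhu \cite{WZ}. Since $4\lambda_0$ lies at the lower end of \eqref{eq:chain}, these results give no upper bound for $\beta$ or $\ell$.

\subsection{Volume entropy: failure of a natural conjecture.}

Kazaras, Song and Xu \cite{KSX} proved that every closed hyperbolic three-manifold carries a metric with $\RRR\ge-6$ and $\hv>2$. They shorten a closed geodesic by changing the metric in a very thin tube around it. Distances are sensitive to such a change, but a Brownian path rarely enters the tube. The counterexamples therefore leave open the part of the conjecture that concerns the other terms of \eqref{eq:chain}. We phrase it as follows.

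\begin{problem}
Let $(M,g)$ be a closed aspherical three-manifold with $\RRR\ge-6$. Is it true that $\beta\le4$ and $\ell\le2$? Is such an entropy bound still strong enough to give \eqref{eq:perelman}?
\end{problem}

To place the problem on a single scale, consider the \emph{R\'enyi entropies}
\[
\beta_q=\limsup_{t\to\infty}\frac{1}{(1-q)\,t}\log\int_{\Mt}p_t^q\,d\mu\quad(q>0,\ q\neq1),\qquad\beta_1=\beta .
\]
Their analogues for random walks are studied in \cite{GPT}. By Jensen's inequality, $\beta_q$ is nonincreasing in $q$. The normalized quantity $q\beta_q$ equals $4\lambda_0$ at $q=2$, equals $\beta$ at $q=1$, and tends to $\hv^2$ as $q\to0^+$ (Lemma~\ref{lem:qsmall}). Thus the inequality $q\beta_q\le4$ is the theorem of Munteanu and Wang at one end of the scale, and the refuted conjecture at the other.

\subsection{A potential-theoretic approach to entropy bounds.}

Our main result proves this inequality well beyond the value $q=1$.

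\begin{theorem}[Entropy Comparison]\label{thm:main}
Let $(M,g)$ be a closed aspherical Riemannian three-manifold with $\RRR\ge-6$. Then
\[
\beta_q\le\frac4q\qquad\text{for every }\ \frac14\le q\le2 .
\]
In particular, $\beta\le4$ and $\ell\le2$. Equality holds in any one of these inequalities if and only if $g$ is hyperbolic.
\end{theorem}

A topological assumption is needed. The manifold $(\mathbb S^2\times\mathbb S^1)\#(\mathbb S^2\times\mathbb S^1)$ has metrics with $\RRR>0$, and they satisfy $\lambda_0>0$ because the fundamental group is not amenable \cite{Bro}. Scaling such a metric down makes every $\beta_q$ with $q\le2$ as large as we wish.

The next theorem answers the second half of the problem.

\begin{theorem}[Entropy and Volume]\label{thm:vol}
Let $(M,g_0)$ be a closed hyperbolic three-manifold, and let $g$ be a metric on $M$ with $\RRR\ge-6$. Then
\[
4\left(\frac{\Vol(M,g_0)}{\Vol(M,g)}\right)^{2}\le\ \beta(g)\ \le\ 4 .
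\]
\end{theorem}

This contains the known theorem \eqref{eq:perelman} and its equality case. The Ricci flow plays no role in the proof.

Our method comes from the work of Agostiniani, Borghini and Mazzieri \cite{ABM} on mass in the presence of a cosmological constant. They integrate the mean curvature and powers of the gradient over the level sets of a potential, leave the \emph{structural coefficients} of this expression undetermined, and then select them so that the derivative is a sum of squares vanishing on a chosen model. The underlying use of the Gauss--Bonnet theorem on level sets of potentials goes back to \cite{Ste,MW1,AMO}.

We modify their scheme in two ways. First, our potentials solve $\Delta v=b|\na v|$, an equation introduced for a different purpose by Hirsch, Kazaras and Khuri \cite{HKK}. Powers of $v$ are barriers for the heat kernel. Unlike the resolvent kernel, $v$ has no local minima, so its level sets are connected. Second, we do not fix the model in advance. We tune the coefficients to the space form in which the potential has the same critical exponent of integrability as it has in $\Mt$. The monotonicity formula then bounds the curvature of that space form.

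\subsection{The limit $q\to0^+$ and further perspectives.}

Theorem~\ref{thm:main} also says something about the original conjecture.

\begin{corollary}\label{cor:hvol}
Let $(M,g)$ be a closed aspherical three-manifold with $\RRR\ge-6$ and $\Ric\ge-2K^2g$, where $K\ge1$. Then
\[
\hv\le\frac{K+\sqrt{K^2+48}}{4}.
\]
In particular, $\RRR\ge-6$ and nonpositive sectional curvature imply $\hv<2.07$.
\end{corollary}

For comparison, Bishop's theorem gives $2K$ in the first case and $\sqrt6\approx2.45$ in the second.

Since $q\beta_q\to\hv^2$, the metrics of \cite{KSX} violate $\beta_q\le4/q$ for all small $q$. Hence a positive lower bound on $q$ is necessary in Theorem~\ref{thm:main}. We do not determine the optimal one, nor whether $\hv\le2$ holds in nonpositive curvature.

\subsection{Organization of the paper.}

Section~\ref{sec:MF} contains the monotonicity formula. In Section~\ref{sec:sel} we select its coefficients and estimate the critical exponent. Theorem~\ref{thm:main} and Corollary~\ref{cor:hvol} are proved in Section~\ref{sec:main}, and Theorem~\ref{thm:vol} in Section~\ref{sec:vol}. Appendix~\ref{app} lists the standard estimates (A1)--(A4) used throughout, and proves two general facts about $\beta_q$.

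\section{Monotonicity formulas for potentials with drift}\label{sec:MF}

In this section and the next, $(M,g)$ is closed and aspherical, and $\hv>0$. Then $\Mt$ is contractible, has one end, and has bounded geometry. By (A1), (A4) and dominated convergence, the Green's function $G=\int_0^\infty p_t\,dt$ is finite away from $o$ and tends to zero at infinity.

\begin{definition}\label{def:pot}
Let $b\ge0$, and let $B\subset\Mt$ be a compact connected smooth domain. A \emph{potential with drift $b$} is a proper function $z:\Mt\setminus\mathrm{int}\,B\to[t_0,\infty)$ such that $z=t_0$ on $\pa B$,
\begin{equation}\label{eq:z}
\Delta z=|\na z|^2-b\,|\na z| ,
\end{equation}
and $\|\na z\|_{C^{1,1/2}}\le C_0$ for some constant $C_0\ge1$.
\end{definition}

Equation \eqref{eq:z} says that $v=e^{-z}$ solves $\Delta v=b|\na v|$. This can be read as a linear equation $\Delta v=\langle W,\na v\rangle$ with $|W|\le b$. Hence the strong maximum principle and the Harnack inequality apply to $v$.

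\begin{lemma}\label{lem:exist}
Fix a small closed geodesic ball $B$ centered at $o$. For every $b\in(0,12]$ there is a potential $z_b$ with drift $b$ and $t_0=0$, with a constant $C_0$ independent of $b$. Moreover, if $e^{-t_0}$ is a regular value of $G$, then $-\log G$ is a potential with drift $0$ outside $\{G\ge e^{-t_0}\}$.
\end{lemma}

\begin{proof}
Exhaust $\Mt$ by smooth bounded domains $\Omega_j\supset B$. In $\Omega_j\setminus B$ consider the equation $\Delta v=\tau b|\na v|$, $\tau\in[0,1]$, with $v=1$ on $\pa B$ and $v=0$ on $\pa\Omega_j$. Every solution lies between $0$ and $1$, and linear $W^{2,p}$ estimates bound it in $C^{1,1/2}$. The Leray--Schauder theorem gives a solution $v_j$ for $\tau=1$.

By Schauder estimates, the $v_j$ are locally bounded in $C^{2,1/2}$ up to $\pa B$, uniformly in $j$ and $b$. They are subharmonic, so $v_j\le CG$. A subsequence therefore converges to a solution $v$ that equals $1$ on $\pa B$ and tends to zero at infinity. It is positive by the strong maximum principle.

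The same estimates, together with the Harnack inequality and bounded geometry, bound the $C^{2,1/2}$ norm of $v$ near any point $y$ by $Cv(y)$. So $z_b=-\log v$ has the required properties. The last estimate also applies to $G$, and $\{G\ge e^{-t_0}\}$ is connected by the maximum principle.
\end{proof}

Given a potential $z$, we write
\[
a=|\na z|,\qquad\Sigma_t=\{z=t\}.
\]
On $\{a>0\}$ the function $z$ is smooth. There we denote by $\hh$, $\mathring\hh$ and $\HH$ the second fundamental form of the level sets with respect to $\nu=\na z/a$, its traceless part and its trace. We write $\RRR^\Sigma$ for their scalar curvature. Integrands containing $\mathring\hh$ are set to zero on $\{a=0\}$.

For \emph{structural coefficients} $\sigma,c\in\mathbb R$, define
\begin{equation}\label{eq:P}
L(\sigma)=\frac{32\sigma-19\sigma^2-4}{12},\qquad
P(a)=L(\sigma)\,a^2+\Big[\frac{2b}{3}(1-4\sigma)+c(1-\sigma)\Big]a-\frac{b^2}{3}-bc .
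\end{equation}

\begin{theorem}[Monotonicity Formula]\label{thm:MF}
Let $z$ be a potential with drift $b$, and let $\sigma,c\in\mathbb R$. There is a constant $C_1=C_1(C_0,\sigma,c)$ such that, for every Lipschitz function $\varphi\ge0$ with compact support in $(t_0,\infty)$,
\begin{multline}\label{eq:MF}
\int a\Big[\frac{|\mathring\hh|^2}{2}+\frac{\RRR}{2}+P(a)\Big]e^{-\sigma z}\varphi(z)\,d\mu\\
\le4\pi\int e^{-\sigma t}\varphi(t)\,dt+C_1\int a\,e^{-\sigma z}|\varphi'(z)|\,d\mu .
\end{multline}
\end{theorem}

\begin{remark}
The quantity behind \eqref{eq:MF} is
\[
\mathfrak m(t)=4\pi\int_{t_0}^te^{-\sigma\tau}d\tau-e^{-\sigma t}\int_{\Sigma_t}a\Big(\HH-\frac{3\sigma}{2}a-c\Big)dA .
\]
The proof shows that $\mathfrak m$ is nondecreasing when $\RRR/2+P(a)\ge0$. It is modelled on the mass functionals of \cite[Section 2]{ABM}. The vector field and the cut-off below are adapted from the same place.
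\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:MF}]
\emph{Step 1: the level sets.} The right-hand side of \eqref{eq:z} is Lipschitz, so $z\in W^{3,p}_{\rm loc}$ for all $p<\infty$. In dimension three, Sard's theorem holds for functions in $W^{3,p}_{\rm loc}$ with $p>3$ \cite{deP}. Thus almost every $t>t_0$ is a regular value.

Fix such a $t$. By the maximum principle, every component of $\{z<t\}$ reaches $\pa B$, and every component of $\{z>t\}$ is unbounded. As $\Mt$ has one end, both $B\cup\{z<t\}$ and $\{z>t\}$ are connected. Since $H_1(\Mt)=0$, the Mayer--Vietoris sequence shows that the closed surface $\Sigma_t$ is connected. Therefore
\begin{equation}\label{eq:GB}
\int_{\Sigma_t}\frac{\RRR^\Sigma}{2}\,dA\le4\pi .
\end{equation}

\emph{Step 2: the pointwise identity.} On $\{a>0\}$ set
\[
X=\na a-(\Delta z)\,\nu,\qquad Y=X+\Big(c+\frac{3\sigma}{2}a\Big)\na z .
\]
We have $\langle\na a,\nu\rangle=\Delta z-a\HH$ and $|\na^2z|^2-|\na a|^2=a^2|\hh|^2+|\na^\Sigma a|^2$. With Bochner's formula and \eqref{eq:z}, this gives
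\begin{align}
\langle X,\na z\rangle&=-a^2\HH,\notag\\
\dv X&=a\big(|\hh|^2+\Ric(\nu,\nu)\big)+\frac{|\na^\Sigma a|^2}{a}-a\HH\,(a-b),\label{eq:divX}\\
\dv(Y-X)&=-\frac{3\sigma}{2}a^2\HH+(c+3\sigma a)(a^2-ba).\notag
\end{align}
The Gauss equation reads $|\hh|^2+\Ric(\nu,\nu)=\frac12(\RRR-\RRR^\Sigma+|\mathring\hh|^2)+\frac34\HH^2$.

Put $\mathcal D=e^{\sigma z}\dv(e^{-\sigma z}Y)$ and $N=(1+\sigma/2)a-b$. The terms of $\mathcal D/a$ that contain $\HH$ are $\frac34\HH^2-N\HH$. The terms that depend only on $a$ are
\[
(c+3\sigma a)(a-b)-\sigma a\Big(c+\frac{3\sigma}{2}a\Big)=P(a)+\frac{N^2}{3}.
\]
Completing the square, we obtain
\begin{equation}\label{eq:id}
\frac{\mathcal D}{a}=-\frac{\RRR^\Sigma}{2}+\frac{|\mathring\hh|^2}{2}+\frac{\RRR}{2}+P(a)+\frac{|\na^\Sigma a|^2}{a^2}+\frac34\Big(\HH-\frac{2N}{3}\Big)^2 .
\end{equation}

\emph{Step 3: the critical set.} The function $a\HH$ is bounded, because $\na^2z$ is. Hence $|\langle Y,\na z\rangle|\le C_1a$, and \eqref{eq:divX} shows that $\mathcal D$ is bounded below. Also, $Y=\na a+O(a)$, so $\langle Y,\na a\rangle\ge-Ca^2$.

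Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. The divergence theorem for the field $\chi(a/\delta)\varphi(z)e^{-\sigma z}Y$ gives
\[
\int\chi(a/\delta)\,\mathcal D\,e^{-\sigma z}\varphi(z)\,d\mu\le C_1\int a\,e^{-\sigma z}|\varphi'(z)|\,d\mu+C\delta\int e^{-\sigma z}\varphi(z)\,d\mu .
\]
Let $\delta\to0$. By monotone convergence, $\mathcal De^{-\sigma z}\varphi(z)$ is integrable on $\{a>0\}$, and its integral is at most the first term on the right. We now apply the coarea formula, insert \eqref{eq:id} and \eqref{eq:GB}, and discard the last two terms of \eqref{eq:id}. The result is \eqref{eq:MF}.
\end{proof}

\section{Selecting the coefficients: the critical exponent}\label{sec:sel}

From now on $\RRR\ge-6$. For $b\in(0,12]$, let $z=z_b$ and $C_0$ be given by Lemma~\ref{lem:exist}. The \emph{critical exponent} of $z$ is
\[
\sigma(b)=\inf\Big\{s>0:\ \int a\,e^{-sz}\,d\mu<\infty\Big\}.
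\]

\begin{lemma}\label{lem:crit}
We have $\sigma(b)<1$ and $b/(1-\sigma(b))\le\max\{C_0,12\}$. Moreover, $e^{-sz}$ is integrable for every $s>\sigma(b)$.
\end{lemma}

\begin{proof}
Let $0<s<1$ satisfy $(1-s)C_0<b$. Then
\[
\dv(e^{-sz}\na z)=a\,e^{-sz}\big((1-s)a-b\big)\le-\big(b-(1-s)C_0\big)\,a\,e^{-sz}.
\]
Integrate over $\{z<t\}$, with $t$ regular. The flux through $\Sigma_t$ is positive, so $\int ae^{-sz}d\mu$ is bounded in terms of the flux through $\pa B$. Thus $\sigma(b)\le\max\{0,1-b/C_0\}$, which proves the first assertion.

Now let $s>\sigma(b)$. By the coarea formula, $\int e^{-st}|\Sigma_t|\,dt<\infty$. So every interval $[t,t+1]$ contains a regular value $\tau$ with $|\Sigma_\tau|\le Ce^{st}$. By (A4), $|\{z<t\}|\le C_\ep e^{(1+\ep)st}$ for every $\ep>0$. Since $s>\sigma(b)$ and $\ep$ are arbitrary, the second assertion follows.
\end{proof}

We enlarge $C_0$ so that $C_0\ge12$.

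\subsection{The model.}

In the space form of curvature $-\kappa^2$, a Busemann function $r$ satisfies $|\na r|=1$ and $\Delta r=2\kappa$. The function $a_0r$ solves \eqref{eq:z} when $a_0=b+2\kappa$. The area element of its level sets grows like $e^{\sigma t}$, where $\sigma=2\kappa/a_0$. Conversely, given $b>0$ and $\sigma\in(0,1)$, we define
\begin{equation}\label{eq:sel}
a_0=\frac{b}{1-\sigma},\qquad\kappa=\frac{\sigma a_0}{2},\qquad c=-\frac{2L(\sigma)a_0}{1-\sigma}-\frac23(1-4\sigma)a_0 .
\end{equation}
Then $a_0=b+2\kappa$ and $\sigma=2\kappa/(b+2\kappa)$. The coefficient $c$ is chosen so that $P'(a_0)=0$. Using $L(\sigma)+\frac13(1-\sigma)(1-7\sigma)=\frac34\sigma^2$, we find
\begin{equation}\label{eq:square}
P(a)=L(\sigma)(a-a_0)^2+3\kappa^2 .
\end{equation}
The concave function $L$ is positive at $0.14$ and at $1$. Hence $L\ge L_0>0$ on $[0.14,1]$. This range is the origin of the restriction $q\ge1/4$.

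\subsection{The deficit.}

For $\sigma\in[0.14,1)$, consider the nonnegative function
\[
Q=a\Big[\frac{|\mathring\hh|^2}{2}+\frac{\RRR+6}{2}+L(\sigma)(a-a_0)^2\Big].
\]
By \eqref{eq:square}, the integrand on the left of \eqref{eq:MF} is $\big(Q+3(\kappa^2-1)a\big)e^{-\sigma z}\varphi(z)$. Set $D=\mathrm{diam}(M)+1$.

\begin{lemma}\label{lem:coercive}
Suppose that $g$ is not hyperbolic. There is $\delta>0$ with the following property. If $b\in(0,12]$, $\sigma\in[0.14,1)$, $a_0=b/(1-\sigma)\in[1,C_0]$ and $B_{2D}(y)\cap B=\emptyset$, then
\[
\int_{B_D(y)}Q\,d\mu\ \ge\ \delta\int_{B_D(y)}a\,d\mu .
\]
\end{lemma}

\begin{proof}
Otherwise there are $b_j,\sigma_j,y_j$ for which the inequality fails with $\delta=1/j$. We apply deck transformations and pass to a subsequence. Then $y_j\to y$, the parameters converge to $b,\sigma,a_0$ with $b=(1-\sigma)a_0$, and the potentials converge in $C^2(B_{3D/2}(y))$ after subtracting constants. Let $z$ be the limit and $a=|\na z|$.

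The integrals of $Q_j$ tend to zero, so $a(a-a_0)^2=0$ on $B_D(y)$. By continuity, either $a\equiv0$ or $a\equiv a_0$ on this ball.

In the first case, $\sup_{B_D(y_j)}a_j\to0$. So $Q_j\ge L_0a_j/4$ on $B_D(y_j)$ for large $j$, a contradiction.

In the second case, $\mathring\hh=0$ and $\RRR=-6$ on $B_D(y)$, and $\Delta z=\sigma a_0^2$. Hence $r=z/a_0$ is smooth, $|\na r|=1$, and $\na^2r=k(g-dr\otimes dr)$ with $k=\sigma a_0/2>0$. Locally, $g=dr^2+e^{2kr}g_\Sigma$ for a surface metric $g_\Sigma$ independent of $r$, and
\[
-6=\RRR=e^{-2kr}\,\RRR_{g_\Sigma}-6k^2 .
\]
Varying $r$, we get $\RRR_{g_\Sigma}=0$ and $k=1$. So $g$ has curvature $-1$ on $B_D(y)$. This ball projects onto $M$, contradicting the hypothesis.
\end{proof}

\subsection{An estimate for the critical exponent.}

\begin{proposition}\label{prop:crit}
Suppose that $g$ is not hyperbolic. There is $\kappa_0\in(0,1)$ such that
\[
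\sigma(b)\le\frac{2\kappa_0}{b+2\kappa_0}\qquad\text{for every }b\in(0,12].
\]
\end{proposition}

\begin{proof}
Let $\delta$ be given by Lemma~\ref{lem:coercive}, and set
\[
\delta_1=\delta\,e^{-4C_0D}\,\frac{\min_y|B_D(y)|}{\max_y|B_D(y)|},\qquad\kappa_0=1-\min\Big\{\frac1{100},\frac{\delta_1}{12}\Big\}.
\]
Suppose that the conclusion fails for some $b$. Take $\sigma=\sigma(b)$ and define $a_0,\kappa,c$ by \eqref{eq:sel}. Then $\kappa>\kappa_0$. With Lemma~\ref{lem:crit}, this gives
\[
\sigma>\frac{1.98}{13.98}>0.14,\qquad1\le a_0\le C_0,\qquad3(\kappa^2-1)\ge-\frac{\delta_1}{2}.
\]

Fix $\ep\in(0,\sigma)$ with $C_1\ep\le\delta_1/4$. For $T>2$ let
\[
\phi_T(t)=e^{\ep\min\{t,\,2T-t\}},\qquad\psi=e^{-\sigma z}\phi_T(z),\qquad I_T=\int a\,\psi\,d\mu .
\]
Since $\psi\le e^{2\ep T}e^{-(\sigma+\ep)z}$, the integral $I_T$ is finite. Below, $C$ denotes constants independent of $T$.

Apply \eqref{eq:MF} with $\varphi(t)=\min\{(t-1)_+,1\}\,\phi_T(t)$. This function does not have compact support, but it can be truncated at infinity, because $I_T<\infty$ and $Q\ge0$. Using $|\phi_T'|\le\ep\phi_T$ and $\ep<\sigma$, we obtain
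\begin{equation}\label{eq:upper}
\int_{\{z>2\}}Q\,\psi\,d\mu\le C+\Big(\frac{\delta_1}{2}+C_1\ep\Big)I_T\le C+\frac34\,\delta_1I_T .
\end{equation}

On the other hand, $|\na\log\psi|\le2C_0$. Whenever $B_{2D}(y)\subset\{z>2\}$, Lemma~\ref{lem:coercive} therefore gives
\[
\int_{B_D(y)}Q\,\psi\,d\mu\ge\delta\,e^{-4C_0D}\int_{B_D(y)}a\,\psi\,d\mu .
\]
The condition on $y$ holds outside a fixed compact set. Integrating in $y$ and using Fubini's theorem, we get
\begin{equation}\label{eq:lower}
\int_{\{z>2\}}Q\,\psi\,d\mu\ge\delta_1I_T-C .
\end{equation}

By \eqref{eq:upper} and \eqref{eq:lower}, $I_T$ stays bounded as $T\to\infty$. Hence $\int a\,e^{-(\sigma-\ep)z}d\mu<\infty$, which contradicts the definition of $\sigma(b)$.
\end{proof}

\section{The Entropy Comparison Theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $g$ is hyperbolic. Then $\beta=4$, $\ell=2$, and
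\[
p_t=(4\pi t)^{-3/2}\,\frac{d}{\sinh d}\;e^{-t-d^2/4t}.
\]
For $0<q\le2$, the exponential growth rate of $\int p_t^q\,d\mu$ is
\[
\max_{\omega\ge0}\Big[2\omega-\frac q4(\omega+2)^2\Big]=\frac{4(1-q)}{q}.
\]
So equality holds in all the inequalities.

Suppose now that $g$ is not hyperbolic. We show that all the inequalities are strict. If $\hv=0$, then $\beta_q\le0$ for all $q$, by Lemma~\ref{lem:qsmall} and monotonicity in $q$, and $\ell=0$ by \eqref{eq:chain}. We may thus assume $\hv>0$ and take $\kappa_0$ from Proposition~\ref{prop:crit}.

Let $1/4\le q<1$, and set $b=4\kappa_0(1-q)/q$. Then $b\in(0,12]$ and
\[
\sigma(b)\le\frac{2\kappa_0}{b+2\kappa_0}=\frac{q}{2-q}.
\]
Choose $\theta$ with $1/(2-q)<\theta<1$, and let $u=e^{-\theta z_b}$. Since $\theta q>\sigma(b)$, the function $u^q$ is integrable by Lemma~\ref{lem:crit}. By \eqref{eq:z},
\[
\Delta u=\theta\big(ba-(1-\theta)a^2\big)u\le\lambda u,\qquad\text{where }\ \lambda=\frac{\theta\,b^2}{4(1-\theta)} .
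\]
Thus $e^{\lambda t}u$ is a positive supersolution of the heat equation outside $B$, and it is at least $1$ on $\pa B$.

By (A1), $p_t$ is bounded on $\pa B$ uniformly in $t>0$. Apply the parabolic maximum principle to the Dirichlet heat kernels of an exhaustion of $\Mt$. In the limit we get
\begin{equation}\label{eq:barrier}
p_t\le C\,e^{\lambda t}u\qquad\text{on }\Mt\setminus B,\quad t>0 .
\end{equation}
Also $\int_Bp_t^q\,d\mu\le|B|^{1-q}$ by H\"older's inequality. Hence $\int p_t^q\,d\mu\le Ce^{q\lambda t}$, that is, $\beta_q\le q\lambda/(1-q)$. Letting $\theta\to1/(2-q)$, we conclude that
\begin{equation}\label{eq:strict}
\beta_q\le\frac{q\,b^2}{4(1-q)^2}=\frac{4\kappa_0^2}{q}<\frac4q .
\end{equation}

The constant $\kappa_0$ does not depend on $q$, and $\beta\le\beta_q$. Letting $q\to1$ gives $\beta\le4\kappa_0^2<4$. Then $\ell<2$ by \eqref{eq:chain}, and $\beta_q<4/q$ for $1<q\le2$ by Lemma~\ref{lem:qlarge}.
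\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hvol}]
Theorem~\ref{thm:main} and Lemma~\ref{lem:qsmall}, with $q=1/4$, give $\hv^2-K\hv/2\le3$. This is the stated bound. If the sectional curvature is nonpositive, then $M$ is aspherical, and $\Ric(e,e)=\RRR/2-\sec(e^\perp)\ge-3$ for every unit vector $e$. So we can take $K^2=3/2$.
\end{proof}

\section{A lower bound for the entropy in terms of the volume}\label{sec:vol}

We now combine the case $b=0$ of Theorem~\ref{thm:MF} with the barycenter method of Besson, Courtois and Gallot \cite{BCG}, using $-\log G$ in place of the distance. The relation between $-\log G$ and entropy in Step 2 is familiar for random walks \cite{BHM}.

\begin{proof}[Proof of Theorem~\ref{thm:vol}]
The upper bound is part of Theorem~\ref{thm:main}. For the lower bound we may assume that $M$ is oriented, by passing to a double cover. Write $V$ and $V_0$ for the volumes of $g$ and $g_0$, and $\Gamma=\pi_1(M)$.

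Let $z$ be a smooth function on $\Mt$ that equals $-\log G$ outside a compact set, and let $a=|\na z|$. For small $\ep>0$ set
\[
w=e^{-(1+\ep)z},\qquad Z=\int w\,d\mu,\qquad\langle f\rangle=\frac1Z\int f\,w\,d\mu .
\]
The flux of $G$ through its level sets is $1$, so $\int_{\Sigma_t}a\,dA=e^t$ for large regular $t$. By the coarea formula,
\begin{equation}\label{eq:flux}
\int a^2w\,d\mu=\frac1\ep+O(1).
\end{equation}
Since $\Gamma$ is not amenable, $\lambda_0>0$ \cite{Bro}. Testing with $(\sqrt w-\delta)_+$ and letting $\delta\to0$ gives $Z\le C/\ep$. Since $a$ is bounded, \eqref{eq:flux} also gives $Z\ge1/(C\ep)$.

\emph{Step 1: the monotonicity formula.} Take $b=0$, $\sigma=1$ and $c=0$, so that $P(a)=\frac34a^2$. Apply \eqref{eq:MF} with a function $\varphi$ equal to $e^{-\ep t}$ for large $t$, truncating at infinity as before. Since $\RRR\ge-6$, we get $\int(\frac34a^3-3a)\,w\,d\mu\le C+C\ep Z$. Hence
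\begin{equation}\label{eq:cubic}
\langle a^3\rangle\le4\langle a\rangle+O(\ep)\le4\langle a^2\rangle^{1/2}+O(\ep).
\end{equation}

\emph{Step 2: the entropy.} The argument for \eqref{eq:barrier}, with the barrier $G$, shows that $p_t\le Ce^{-z}$ on $\Mt$ for $t\ge1$. For $\beta'>\beta$ it follows that
\[
\int z\,p_t\,d\mu\le C-\int p_t\log p_t\,d\mu\le C'+\beta't .
\]
By Jensen's inequality,
\[
Z+O(1)=\int G\,e^{-\ep z}d\mu\ge\int_1^\infty\!\!\int p_t\,e^{-\ep z}d\mu\,dt\ge\int_1^\infty e^{-\ep(C'+\beta't)}dt .
\]
So $\liminf_{\ep\to0}\ep Z\ge1/\beta'$. With \eqref{eq:flux}, this gives
\begin{equation}\label{eq:quad}
\limsup_{\ep\to0}\,\langle a^2\rangle\le\beta .
\end{equation}

\emph{Step 3: equidistribution.} For $\gamma\in\Gamma$ let $w_\gamma=w\circ\gamma^{-1}$, and define $z_\gamma$, $a_\gamma$ likewise. The sum $S=\sum_\gamma w_\gamma$ is a function on $M$ with integral $Z$, and $|\na\log S|\le C$. Outside a compact set, $\Delta w=\ep(1+\ep)a^2w$. So $\int_M|\Delta S|\,d\mu\le C$, by \eqref{eq:flux}.

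The functions $VS/Z$ are therefore equi-Lipschitz and have mean value $1$, and their Laplacians tend to zero in $L^1$. It follows that $VS/Z\to1$ uniformly as $\ep\to0$.

\emph{Step 4: the barycenter map.} The metric $g_0$ gives an action of $\Gamma$ on $\mathbb H^3$. Let $m$ be the visual probability measure on $\pa\mathbb H^3$ seen from a fixed point, and let $\mathcal B_\xi$ be the Busemann functions normalized at that point. For $y\in\Mt$, let $F(y)$ be the unique minimum point of
\[
x\longmapsto\int\mathcal B_\xi(x)\,dm_y(\xi),\qquad m_y=\frac1{S(y)}\sum_\gamma w_\gamma(y)\,\gamma_*m .
\]
As in \cite{BCG}, the map $F$ is $C^1$ and equivariant. It descends to a map $(M,g)\to(M,g_0)$ of degree one.

Consider the quadratic forms $\mathsf A=\int d\mathcal B_\xi\otimes d\mathcal B_\xi\,dm_y$ at $F(y)$ and $\mathsf E=S^{-1}\sum_\gamma w_\gamma\,dz_\gamma\otimes dz_\gamma$ at $y$. Differentiate the equation $\int d\mathcal B_\xi\,dm_y=0$, and use $\na^2\mathcal B_\xi=g_0-d\mathcal B_\xi\otimes d\mathcal B_\xi$ and the Cauchy--Schwarz inequality. For all vectors $e$ at $y$ and $e'$ at $F(y)$, this gives
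\[
\big|(g_0-\mathsf A)(dF(e),e')\big|\le(1+\ep)\,\mathsf A(e',e')^{1/2}\,\mathsf E(e,e)^{1/2}.
\]
The form $\mathsf A$ is positive definite with trace $1$. For such forms, $(\det\mathsf A)^{1/2}\le(\sqrt3/2)^3\det(g_0-\mathsf A)$ by \cite[Appendix B]{BCG}. Also $\det\mathsf E\le(\mathrm{tr}\,\mathsf E/3)^3$. Taking determinants, and then using Jensen's inequality, we find
\[
|\mathrm{Jac}\,F|\le\frac{(1+\ep)^3}{8}(\mathrm{tr}\,\mathsf E)^{3/2}\le\frac{(1+\ep)^3}{8\,S}\sum_\gamma w_\gamma\,a_\gamma^3 .
\]

Integrating over $M$ and using Step 3, we get $V_0\le(1+o(1))\,V\langle a^3\rangle/8$. By \eqref{eq:cubic} and \eqref{eq:quad}, letting $\ep\to0$ gives $V_0\le V\sqrt\beta/2$.
\end{proof}

\appendix

\section{Heat kernel estimates on covers of closed manifolds}\label{app}

The following standard facts hold on the universal cover of any closed Riemannian three-manifold, with constants depending on the metric.

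\begin{itemize}
\item[(A1)] For every $\ep>0$ and $t>0$, $\ p_t\le C_\ep\max\{1,t^{-3/2}\}\exp\big(-d^2/((4+\ep)t)\big)$ \cite{Gri}.
\item[(A2)] If $\Ric\ge-2K^2g$, then $p_t$ is at least the heat kernel of the space form of curvature $-K^2$ \cite{CY}. In particular, $p_t\ge(4\pi t)^{-3/2}\exp\big(-(d+2Kt)^2/4t\big)$.
\item[(A3)] Locally uniformly in $t>0$, $\ |\na p_t|+|\na^2p_t|\le Ce^{Cd}p_t$. This follows from the gradient estimate of \cite{Kot}, the Harnack inequality of \cite{LY} and interior estimates.
\item[(A4)] If $\hv>0$, then $\sup p_t\le Ct^{-2}$ for $t\ge1$, and $|\pa E|\ge C^{-1}|E|/\log|E|$ for every smooth bounded domain $E$ with $|E|\ge2$ \cite{CSC,VSC}.
\end{itemize}

\begin{lemma}\label{lem:qsmall}
If $\Ric\ge-2K^2g$ and $0<q<1$, then
\[
\hv^2-2qK\hv\ \le\ q(1-q)\,\beta_q\ \le\ \hv^2 .
\]
In particular, $q\beta_q\to\hv^2$ as $q\to0^+$.
\end{lemma}

\begin{proof}
Integrate (A1), using $|B_r(o)|\le C_\ep e^{(\hv+\ep)r}$, and let $\ep\to0$. This gives
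\[
(1-q)\beta_q\le\max_{\omega\ge0}\big[\hv\,\omega-q\omega^2/4\big]=\hv^2/q .
\]
Integrating (A2) over $B_{\omega t}(o)$ gives $(1-q)\beta_q\ge\hv\,\omega-q(\omega+2K)^2/4$ for every $\omega>0$. If $\hv>qK$, the choice $\omega=2\hv/q-2K$ yields the lower bound. Otherwise the lower bound is nonpositive, and it holds because $\beta_q\ge0$, as $p_t$ is bounded for $t\ge1$.
\end{proof}

\begin{lemma}\label{lem:qlarge}
For $1<q\le2$, we have $q\beta_q\le\beta$.
\end{lemma}

\begin{proof}
By monotonicity in $q$, we may assume $q<2$. Let $\tau=(2-q)/q$ and $\rho=p_{\tau t}$, and set
\[
\mathcal S(t)=-\int p_t\log p_t\,d\mu,\qquad\mathcal C(t)=-\int\rho\log p_t\,d\mu .
\]
By (A1)--(A3), we can differentiate under the integral sign and integrate by parts. We get $\mathcal S'=\int|\na p_t|^2/p_t\,d\mu$ and
\[
\mathcal C'(t)=\int\Big[(1+\tau)\langle\na\rho,\na\log p_t\rangle-\rho\,|\na\log p_t|^2\Big]d\mu\le\frac{(1+\tau)^2}{4}\int\frac{|\na\rho|^2}{\rho}\,d\mu=\frac{\mathcal S'(\tau t)}{q^2}.
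\]
Hence $\mathcal C(t)\le\mathcal S(\tau t)/(\tau q^2)+C$ for $t\ge1$. By Jensen's inequality for the measure $\rho\,d\mu$,
\[
\log\int p_t^q\,d\mu\ \ge\ \mathcal S(\tau t)-q\,\mathcal C(t)\ \ge\ -\frac{q-1}{2-q}\,\mathcal S(\tau t)-C .
\]
Divide by $(1-q)t$ and let $t\to\infty$. This gives $\beta_q\le\tau\beta/(2-q)=\beta/q$.
\end{proof}

\end{document}
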